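\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathcal C}

\title{The maximal rank conjecture in arbitrary characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Maximal Rank Conjecture predicts the Hilbert function of a general curve embedded in $\PP^r$, $r\ge 3$, by a general linear series. Larson proved it over the complex numbers. We prove it over every algebraically closed field, with no restriction on the degree, the genus or the characteristic. The main tool is a criterion for the hyperplane section of a curve to impose independent conditions on an arbitrary linear system, even when some of its points are prescribed. The proof does not use the characteristic zero case or any computer calculation.

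Mathematics Subject Classification 14H51, 14H50, 14G17
\end{abstract}

\maketitle

A general curve of genus $g$ has a nondegenerate map of degree $d$ to $\PP^r$ exactly when $\rho=(r+1)d-rg-r(r+1)\ge 0$. For $r\ge 3$, the general such map is an embedding. The Maximal Rank Conjecture, which goes back to Severi, says that for its image $C$ each restriction map
\[ H^0(\PP^r,\OO(m))\longrightarrow H^0(C,\OO_C(m)) \]
is injective or surjective. This determines the number of independent hypersurfaces of each degree that contain $C$.

Over the complex numbers, the conjecture was proved by Hirschowitz for rational space curves \cite{Hi}, and by Ballico and Ellia for nonspecial curves and for space curves \cite{BE1}, \cite{BE2}. Larson settled it in \cite{L1}, the last of a series of papers, by an induction whose numerical part is checked by computer.

Much of the theory of general curves is known in every characteristic. This includes the Gieseker-Petri Theorem \cite{JP1}, the irreducibility of the family of curves above \cite{FL}, \cite{LLV}, and the Interpolation Theorem of Larson and Vogt \cite{LV}. For maximal rank, the tropical method of Jensen and Payne is independent of the characteristic. It covers quadrics \cite{JP2} and some ranges with $m\ge 3$ \cite{JP3}. Reducing Larson's theorem modulo $p$ gives each remaining case only for $p$ outside an unspecified finite set that depends on $d,g,r$.

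In this paper we prove the whole conjecture in every characteristic (see Theorem \ref{main}).

We use Hirschowitz's method in the form given to it in \cite{L1}: the curve degenerates to the union of a curve $Y$ in a hyperplane $H$ and a curve $C$ transverse to $H$. The difficulty is that the points of $C\cap H$ are far from general. Larson adds them to the inductive hypothesis. We show that they impose independent conditions on \emph{every} linear system on $H$, in a range large enough for the induction (see Lemma \ref{free1}, Theorem \ref{section} and Lemma \ref{free2}). For complete linear systems in characteristic zero, hyperplane sections were treated in \cite{L2}. Three other devices come from Larson's work \cite{L1}, \cite{L3}: gluing curves along general points by means of interpolation, splitting off an independently general subcurve, and allowing a few disjoint lines in low genus. For space curves we replace $H$ by a quadric, as in \cite{Hi}, \cite{HH1}, \cite{BE2}.

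\section{Reducible Brill-Noether curves.}

The ground field is algebraically closed of any characteristic. A \emph{curve} in $\PP^r$ is an unramified map from a nodal curve $X$. Its \emph{type} is $(d,g)$, where $d$ is the degree and $g=1-\chi(\OO_X)$. We write
\[ s=g-d+r,\qquad \rho=d-r(s+1). \]
A \emph{BN type} is one with $g\ge0$ and $\rho\ge 0$. For such a type, exactly one component of the space of stable maps dominates $\overline{\mathcal M}_g$ and has nondegenerate general member (\cite{FL}, \cite{JP1}, \cite{LLV}). Its members are the \emph{BN curves}. We use two further results, both valid in every characteristic.

\begin{theorem}[{\cite[Theorem 1.2]{LV}}]\label{interp}
There is a BN curve of type $(d,g)$ through $n$ general points of $\PP^r$ if and only if $(r-1)n\le (r+1)d-(r-3)(g-1)$, except when $(d,g,r)$ is $(5,2,3)$, $(6,4,3)$, $(7,2,5)$ or $(10,6,5)$.
\end{theorem}

In the four exceptional cases, the curves pass through $9,9,9$ and $11$ general points respectively (see \cite[Section 2]{LV} and, for the canonical curves, \cite{St}).

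\begin{theorem}[\cite{L4}]\label{twist}
A general BN curve $C\subset \PP^3$ has $h^0(\NN_C(-2))\le 1$, where $\NN_C$ is the normal bundle, unless its type is $(4,1)$, $(5,2)$, $(6,2)$, $(6,4)$, $(7,5)$ or $(8,6)$.
\end{theorem}

Write $T_X$ for the pull-back to $X$ of the tangent bundle of $\PP^r$. If $H^1(T_X)=0$, every deformation of the source lifts to a deformation of the map. A connected nondegenerate curve with $H^1(T_X)=0$ is therefore BN. The connected curves of a given type with $H^1(\OO_X(1))=0$ form an irreducible family.

We call $X$ \emph{unobstructed} if $H^1(\NN_X)=0$. It then lies on a single component of the space of maps. If $X=A\cup B$ is glued along $\Gamma$ and $H^1(T_A)=H^1(T_B(-\Gamma))=0$, then $H^1(T_X)=0$. The same holds for normal bundles, because $\NN_A$ and $\NN_B$ have finite colength in $\NN_X|_A$ and $\NN_X|_B$ (see \cite{HH2}). For a line $\ell$ and a rational normal curve $R$, with degrees taken on $\PP^1$,
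\[ T_\ell=\OO(2)\oplus\OO(1)^{r-1},\quad \NN_\ell=\OO(1)^{r-1},\quad T_R=\OO(r+1)^{r},\quad \NN_R=\OO(r+2)^{r-1}. \]

The following attachments appear in \cite{Se}, \cite{L3} and \cite{LV}. We give proofs that work in every characteristic.

\begin{lemma}\label{attach}
Let $D$ be a BN curve. Attaching any of the following to $D$ at smooth points gives a BN curve.
\begin{enumerate}[(a)]
\item A line at one or two points.
\item A rational normal curve at between $1$ and $r+2$ points.
\item A rational normal curve at $r+3$ points, provided $\rho(D)\ge r$.
\item A union $R\cup\ell$, where $R$ is a rational normal curve of a hyperplane $H$ attached at $r+1$ points, and the line $\ell$ joins a point of $R$ to a point of $D$ outside $H$.
\end{enumerate}
In (a), (b) and (c), the result is unobstructed if $D$ is.
\end{lemma}

\begin{proof}
The last statement follows from the splittings above. In (a), (b) and (c), the attached curve can follow any small deformation of $D$ with its marked points, so the unions form an irreducible family. It is enough to find one with $H^1(T)=0$.

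Every BN type is reached from a rational normal curve by attaching lines as in (a) and rational normal curves at $r+2$ points. The resulting curves have $H^1(T)=0$. Hence so does the general BN curve, and (a) and (b) follow.

For (c), specialize $D$ to $D_0\cup S$ with $D_0$ a general BN curve. If $g\ge r$, take for $S$ a rational normal curve attached at $r+1$ points. If $g<r$, then $s<0$ and we take for $S$ a line attached at one point. Attach the new curve $R$ at $r+2$ general points of $D_0$ and one of $S$. The same curve is obtained from $D_0$ by attaching first $R$ and then $S$, as in (a) and (b). So it has $H^1(T)=0$.

For (d), consider the evaluation map $\overline{\mathcal M}_{0,r+2}(\PP^r,r)\to(\PP^r)^{r+2}$. Source and target are smooth, and their dimensions differ by $r-1$. A nondegenerate irreducible curve of degree $r$ cannot contain $r+1$ points of $H$. Near $R\cup\ell$ the fiber therefore consists of curves of the same shape, and has dimension $(r-2)+1$. So the evaluation map is flat there, and $R\cup\ell$ follows a general deformation of $D$ with its marked points. These points move into linearly general position, so $R\cup \ell$ becomes a rational normal curve and (b) applies.
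\end{proof}

\begin{lemma}\label{mult}
For a general BN curve $C$ and $m\ge2$, we have $H^1(\OO_C(m))=0$, and the map $H^0(\OO_{\PP^r}(1))\otimes H^0(\OO_C(m))\to H^0(\OO_C(m+1))$ is onto.
\end{lemma}

\begin{proof}
We need the vanishing of $H^1$ for the pull-backs of $\OO(m)$ and $\Omega_{\PP^r}(m+1)$. On a line, their summands have degree at least $1$. On a rational normal curve, they have degree at least $2r-1\ge r+1$. So $H^1$ vanishes on the curves built in the previous proof.
\end{proof}

Let $h_m(X)$ be the dimension of the space of forms of degree $m$ that vanish on the image of $X$. It is upper semicontinuous in families. Put
\[ N=\binom{m+r}{r},\qquad \chi_m=md+1-g. \]
We say that $X$ has \emph{maximal rank in degree $m$} if $h_m(X)\le\max(0,N-\chi_m)$. A type has maximal rank if its general curve does. By Lemma \ref{mult}, this is the usual notion for BN types and $m\ge 2$, and it suffices to check it on one BN curve.

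Two reductions are available for $r\ge 3$. Attaching a line or an $(r+2)$-secant rational normal curve preserves the condition $h_m=0$, and raises $\chi_m$ by at most $(m-1)r-1$. By induction on $d$, we may therefore assume
\begin{equation}\label{R1} \chi_m\le N+(m-1)r-2. \end{equation}
If $m\ge 3$ and maximal rank is known in degree $m-1$, Lemma \ref{mult} lets us assume
\begin{equation}\label{R2} \chi_{m-1}>\binom{m-1+r}{r}. \end{equation}

\section{Gluing to a curve in a hyperplane.}

In this section $r\ge3$. Let $P$ be either $\PP^r$ or a hyperplane $H$. Fix a BN type $(d',g')$ and an integer $n$. Let $\CC$ be the space of BN curves $C$ of this type with $H^1(T_C)=0$, together with $n$ distinct smooth points mapping to $P$. When $P=H$, we require $C$ to be transverse to $H$ at these points. Write $\CC_\Gamma$ for the fiber over $\Gamma\in P^n$.

\begin{definition}
A \emph{scaffold} through a general $\Gamma\in P^n$ is a nondegenerate curve built by successively adding lines and rational normal curves. The first piece may also be a conic. Each piece is a general curve of its kind through some assigned points of $\Gamma$ and some general points of specified earlier pieces. It is glued to the earlier pieces at the latter points. We require:
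\begin{itemize}
\item each point of $\Gamma$ is assigned once, and each piece after the first is glued at one or more points;
\item the points imposed on a piece are in linearly general position;
\item a line or conic has at most two imposed points, and a rational normal curve has at most $r+3$, of which at most $r+2$ are gluing points.
\end{itemize}
\end{definition}

A scaffold has $H^1(T)=0$. The scaffolds with a given pattern through a given $\Gamma$ form an irreducible family. When $P=H$, a general one is transverse to $H$, as one sees by moving $H$ and $\Gamma$ with the curve fixed. So scaffolds lie in $\CC_\Gamma$.

\begin{lemma}\label{irred}
The space $\CC$ is smooth and irreducible. If there is a scaffold of type $(d',g')$ through $n$ general points of $P$, then $\CC_\Gamma$ is irreducible for general $\Gamma$, and its general member is a general BN curve.
\end{lemma}

\begin{proof}
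Smoothness is clear, and so is irreducibility when $P=\PP^r$. For $P=H$, we show that the monodromy of $C\cap H$, as $C$ varies, is the symmetric group. This is clear if $d'=r$, so let $d'>r$.

The space of BN curves with two marked points having distinct images is irreducible. It maps equivariantly to the space of pairs of distinct points of $\PP^r$, which is homogeneous with connected stabilizers. The fibers are therefore irreducible, and the monodromy is doubly transitive.

Now take a reducible curve as in the proof of Lemma \ref{attach}, and let $H$ be general through one of its nodes. All its other intersections with $H$ are transverse. As $H^1(T)=0$, the universal curve is smooth at the node. By homogeneity, so is the incidence space $\{(C,p):p\in C\cap H\}$. Thus, over the henselization of the base, the incidence space is the union of an irreducible double cover and trivial covers. This gives a transposition, so the monodromy is the symmetric group.

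Since $\CC$ is normal and irreducible, the geometric components of the generic fiber of $\CC\to P^n$ are disjoint and Galois conjugate. The component that contains the scaffolds is Galois invariant, so it is the only one.
\end{proof}

Let $Y\subset H$ be a general BN curve of type $(e,g'')$ in $H=\PP^{r-1}$. Write
\[ s''=g''-e+r-1,\qquad \rho''=e-(r-1)(s''+1),\qquad \kappa=\frac e{r-1}. \]
Let $\nu$ be the largest number of general points of $H$ through which such a curve passes. Outside the exceptions, Theorem \ref{interp} gives $\nu=r+2+\lfloor (3rs''+4\rho'')/(r-2)\rfloor$. For fixed $e$, this number does not decrease when $g''$ decreases. Taking the exceptions into account, we get
\begin{align}
\nu&\ge r-1+\lfloor 3\kappa\rfloor, \label{nu1}\\
\nu&\ge \frac{3r}{r-2}\,\kappa+r-4\qquad (r\ge 4), \label{nu2}
\end{align}
except that for $r=4$ and $e\in\{5,6\}$ one must subtract $3$ from the right side of \eqref{nu2}.

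\begin{lemma}\label{chain}
Assume $s''\ge0$. Let $C$ be a general chain of at least $s''+1$ lines, each glued to $Y$ at a general point. Then $Y\cup C$ is an unobstructed BN curve in $\PP^r$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of gluing points. Allow $Y$ to be any BN curve of $H$ with $H^1(T_H|_Y)=0$ and $H^1(\OO_Y(1)(\Gamma))=0$. The unions $X=Y\cup C$ form an irreducible family. They are unobstructed, because $H^1(\NN_C(-\Gamma))=0$ and there is an exact sequence
\[ 0\to \NN_{Y/H}\to \NN_X|_Y\to\OO_Y(1)(\Gamma)\to0 .\]
So it suffices to find one that is BN.

Take $Y=Y_0\cup R_1\cup\dots\cup R_{s''}$, where $Y_0$ is nonspecial and each $R_i$ is a rational normal curve of $H$ attached to $Y_0$ at $r+1$ points. Glue the line $\ell_{i+1}$ of the chain to $R_i$, and all the other lines to $Y_0$. Both vanishing conditions hold. The curve $Y_0\cup\ell_1$ is nonspecial and nondegenerate, hence BN. Add the $R_i\cup\ell_{i+1}$ by Lemma \ref{attach}(d), and the remaining lines by (a).
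\end{proof}

\begin{proposition}\label{glue}
Let $(d,g)$ be a BN type in $\PP^r$, and let $Y$ be as above with $0\le s''\le s$. Put
\[ \delta=s-s'',\qquad d'=d-e,\qquad g'=d'-n+\delta, \]
where $n\le\min(d',\nu)$. Let $\tau=0$, or let $\tau=1$ and $\delta\ge 2$. Assume
\[ n\ge s''+1+\tau,\qquad n\ge r+\tau+\min(\delta,1),\qquad d'\ge s''+1+r(\delta-\tau). \]
Let $\Gamma$ consist of $n$ general points of $Y$. Then $(d',g')$ is a BN type and $\CC_\Gamma$ is irreducible. Its general member $C$ is a general BN curve, and $C\cup_\Gamma Y$ is a BN curve of type $(d,g)$.
\end{proposition}

\begin{proof}
As $n\le \nu$, the points of $\Gamma$ are general in $H$. We build a scaffold through them. Put $l=d'-r(\delta-\tau)$ and $l_0=\min(l,n-\tau)$, so that $l_0\ge s''+1$. Start with a chain of $l_0$ lines through $l_0$ points of $\Gamma$. If $l>l_0$, then $l_0\ge r$, and we add $l-l_0$ lines joining the two end lines of the chain.

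Next add $\delta-\tau$ rational normal curves. Impose $r+2$ points on each, except that the last has $r+2+\tau$. Distribute the remaining $n-l_0\le r(\delta-\tau)$ points of $\Gamma$ among them. Give at most $r$ to each, at least $\tau$ to the last, and subject to this as many as possible to the first.

If $\delta\ge1$, then $n\ge r+1+\tau$, so the first rational normal curve has at most $l_0+1$ gluing points. Choose two of them on the first line of the chain and one on each subsequent line, as far as needed. Then they are general points of $\PP^r$. Glue each later curve to the preceding one. All imposed points are in linearly general position. The result is a scaffold of degree $d'$ and genus
\[ (l-l_0)+(r+1)(\delta-\tau)+\tau-(n-l_0)=g'. \]

By Lemmas \ref{chain} and \ref{attach}, its union with $Y$ is an unobstructed BN curve of type $(d,g)$. Part (c) of Lemma \ref{attach} is needed at most once, at the last step, and it applies there because $\rho\ge0$. Lemma \ref{irred} now gives all the assertions.
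\end{proof}

In the notation of the proposition,
\begin{equation}\label{dprime} d'=r\delta+s''+1+\rho-\rho''. \end{equation}

\section{Hyperplane sections and arbitrary linear systems.}

Fix independent points $p_1,\dots,p_a\in\PP^a$. A \emph{path} with pattern $c$ is a sequence of points $z_1,z_2,\dots$ outside the hyperplane $\langle p_1,\dots,p_a\rangle$, such that $z_{i+1}$ lies on the line through $z_i$ and $p_{c(i)}$. The paths with a given pattern form an irreducible family. Each point of a general path is a general point of $\PP^a$.

\begin{lemma}\label{path}
For every linear system $W$ on $\PP^a$ and every $l$, there is a pattern whose general path of length $l$ imposes $\min(l,\dim W)$ conditions on $W$.
\end{lemma}

Here and below, $\dim W$ is the dimension of $W$ as a vector space.

\begin{proof}
We may assume $l=\dim W$. Use induction on $a$, the case $a=0$ being trivial. Let $\Lambda_1,\Lambda_2,\dots$ be general hyperplanes through $p_1,\dots,p_{a-1}$. Let $W_j$ be the restriction to $\Lambda_j$ of the subsystem vanishing on $\Lambda_1,\dots,\Lambda_{j-1}$. Then $\sum\dim W_j=l$.

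Choose a pattern for each nonzero $W_j$ by induction, and join these patterns by steps in the direction of $p_a$. Take a general path with the resulting pattern whose $j$-th segment lies in $\Lambda_j$. Each segment is a general path of its own pattern. A form in $W$ that vanishes on the path then vanishes on each $\Lambda_j$ in turn, so it is zero.
\end{proof}

Paths arise as limits of hyperplane sections. Suppose that two branches of a curve cross $H=\{x_0=0\}$ transversally at distinct points $z$ and $p$. The line through points $u,v$ of these branches meets $H$ at $x_0(v)u-x_0(u)v$. As $u\to z$ and $v\to p$, every point of the line $\overline{zp}$ occurs as a limit. Iterating, we obtain the following.

\smallskip
\noindent$(*)$ \emph{Suppose a curve crosses $H$ transversally at $p_1,\dots,p_{r-1}$ and $z_1$. Attach general $2$-secant lines one after another, each joining the component through the latest point to the component through $p_{c(i)}$. The new points of intersection with $H$ specialize to the remaining points of a general path with pattern $c$ starting at $z_1$.}
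\smallskip

\begin{definition}
Let $(d',g')$ be a BN type and $n\le d'$. The triple $(d',g',n)$ is \emph{free} if the following holds for general $\Gamma\in H^n$. For every linear system $W$ on $H$, some $C\in\CC_\Gamma$ is transverse to $H$ and $Z=(C\cap H)\setminus\Gamma$ imposes $\min(d'-n,\dim W)$ conditions on $W$.
\end{definition}

Note that $W$ may depend on $\Gamma$. We write $z=d'-n$ and $\delta=g'-z$, which agrees with the notation of Proposition \ref{glue}. Define
\[ \mu(0)=r,\qquad \mu(2t-1)=tr+1,\qquad \mu(2t)=tr+2\qquad (t\ge1). \]

If $d_0\ge\mu(g_0)$, there is a scaffold of type $(d_0,g_0)$ through $d_0$ general points of $H$. We call it a \emph{core}. To build it, start with a rational normal curve, a line or a conic, according as $g_0$ is zero, odd, or even and positive. Add $\lceil g_0/2\rceil$ rational normal curves, each through $r$ of the points. Glue each to the previous piece at three points, or at two if that piece is the line. Reach the remaining points by $1$-secant lines.

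\begin{lemma}\label{free1}
A triple with $z\ge 1$ is free if $\delta\le0$, or if $\delta\ge 1$ and $n+1\ge\mu(\delta+1)$. For $\delta\ge1$, the latter condition holds if $2n\ge r(\delta+2)$, and also if $\delta=1$ and $n\ge r+1$.
\end{lemma}

\begin{proof}
If $g'=0$, take a core through $\Gamma$ and $z$ further general points. Otherwise put $(d_0,g_0)=(d'-g'+1,1)$ if $\delta\le0$, and $(d_0,g_0)=(n+1,\delta+1)$ if $\delta\ge1$. Then $d_0\ge\mu(g_0)$, $n<d_0\le d'$ and $d'-d_0=g'-g_0$.

Enlarge $\Gamma$ by general points to a set of $d_0-1\ge r$ points, and replace $W$ by the subsystem vanishing at the new points. Choose $p_1,\dots,p_{r-1}$ in this set. Take a core through the set and one more general point $z_1$. Attach $d'-d_0$ secant lines as in $(*)$, with the pattern given by Lemma \ref{path}.
\end{proof}

\begin{theorem}\label{section}
Let $(d,g)$ be a BN type in $\PP^r$, $r\ge 2$, with $s\le0$ or $\rho\ge\binom{r-1}2$. Let $W$ be any linear system on a hyperplane $H_0$. Then the section by $H_0$ of a general BN curve of this type imposes $\min(d,\dim W)$ conditions on $W$.
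\end{theorem}

\begin{proof}
Multiplying $W$ by a fixed form and adding or discarding generators, we may assume $\dim W=d$. We use induction on $r$ and then on $d$. For $r=2$, the bundle $\NN(-1)=\omega(2)$ is nonspecial, so the section is a general set of points. For $s\le0$, use Lemma \ref{free1} with $n=0$.

Assume now $r\ge3$ and $s\ge1$. Put $\beta=\binom{r-2}2$, so that $\rho\ge\beta+r-2$. Let $H$ be a general hyperplane, and put $\Lambda=H\cap H_0$ and $w=\dim W|_\Lambda$. Since $r-1$ general points of $H_0$ span such a $\Lambda$, we have $w\ge r-1$.

Suppose first that $w\ge(r-1)(s+1)+\beta$. Take $Y\subset H$ with $s''=s$ and $\rho''=\beta$. Then $e\le w$, so by induction $Y\cap\Lambda$ imposes $e$ conditions on $W$. Complete $Y$ to a BN curve by a chain of $d-e\ge s+1$ lines, as in Lemma \ref{chain}. The first line meets $H_0$ at a general point. Each later line joins the previous one to $Y$. Choose $p_1,\dots,p_{r-1}\in Y\cap\Lambda$. By $(*)$ and Lemma \ref{path}, applied in $H_0$, the chain imposes the remaining $d-e$ conditions.

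Suppose next that $w<(r-1)(s+1)+\beta$. Take
\[ e=w,\qquad s''=\max\Big(0,\Big\lfloor\frac{w-\beta}{r-1}\Big\rfloor-1\Big),\qquad n=\max\Big(s''+1,\ \min\big(\delta+r,\ r+1+\lceil\rho''/r\rceil\big)\Big). \]
Then $\delta\ge1$ and $0\le\rho''\le\beta+r-2\le\rho$. Moreover $d'\ge s+r\ge n\ge r+1$, and $n\le\nu$ by \eqref{nu1}. In view of \eqref{dprime}, Proposition \ref{glue} applies with $\tau=0$ and gives a BN curve $C\cup Y$.

Either $s''=0$ or $\rho''\ge\beta$, so the inductive hypothesis applies to $Y$. The invariants of $C$ are
\[ s'=\delta+r-n,\qquad \rho'=\rho-\rho''+s''+1+r(n-r-1). \]
By the choice of $n$, either $s'\le0$ or $\rho'\ge\rho$. So the inductive hypothesis applies to $C$ too.

A form in $W$ that vanishes on $Y\cap\Lambda$ vanishes on $\Lambda$. The forms in $W$ vanishing on $\Lambda$ make up a fixed space of dimension $d'$, and no nonzero one vanishes on $C\cap H_0$.
\end{proof}

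\begin{lemma}\label{free2}
Put $\Omega=(3r^2+3r+2)/2$. A triple with $z\ge1$, $n\ge r$ and $n+d'-r\delta\ge\Omega$ is free.
\end{lemma}

\begin{proof}
Let $g_0$ be maximal with $\mu(g_0)\le n$. Then $rg_0\ge2n-2r$. By Lemma \ref{free1}, we may assume $g_0\le\delta$. The type $(z,g'-g_0)$ has Brill-Noether number
\[ z-r(\delta-g_0+r+1)\ \ge\ n+d'-r\delta-r^2-3r\ \ge\ \binom{r-1}2 .\]
By Theorem \ref{section}, some BN curve $B$ of this type, with $H^1(T_B)=0$, has a section that imposes $\min(z,\dim W)$ conditions on $W$.

Take a core of type $(n,g_0)$ through $\Gamma$. Move $B$ by an automorphism fixing $H$ pointwise until it meets the core, and glue the two at that point $p$. Vector fields on $\PP^r$ generate $T_B$, so $H^1(T_B(-p))=0$. Hence the union lies in $\CC_\Gamma$.
\end{proof}

We now state the inductive step. Let $X=C\cup_\Gamma Y$ with $Y\subset H$. Let $W$ be the space of forms of degree $m$ on $H$ that vanish on $Y$. Restriction to $H$ gives
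\[ h_m(X)\le h_{m-1}(C)+\dim W(-Z). \]
Put
\[ N'=\binom{m-1+r}r,\quad N''=N-N',\quad \chi'=\chi_{m-1}(C),\quad \chi''=\chi_m(X)-\chi'=\chi_m(Y)+z. \]
Suppose that $C$ and $Y$ have maximal rank in degrees $m-1$ and $m$, and that $Z$ imposes $\min(z,\dim W)$ conditions on $W$. Then $X$ has maximal rank in degree $m$, provided that
\begin{equation}\label{bal}
\chi'=N',\qquad\text{or}\qquad \chi'\le N'\ \text{ and }\ \chi''\le N''.
\end{equation}
In Proposition \ref{glue}, the fiber $\CC_\Gamma$ is irreducible. So if the triple is free, the general $C\in\CC_\Gamma$ satisfies the condition on $Z$.

\section{Quadrics and space curves.}

We need some types that are not BN. For $1-d\le g\le0$, the general curve of type $(d,g)$ will mean the disjoint union of $-g$ general lines and a general rational curve of degree $d+g$, the \emph{main component}. These types and the BN types with $s\le0$ are called \emph{nonspecial}. A rational curve of degree $e$ passes through $e+1$ general points.

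\begin{lemma}\label{nsglue}
Fix nonspecial types $(d',g')$ in $\PP^r$ and $(e,g'')$ in $H$. Suppose that $n\le\min(d',d'-g')$ and that curves of the second type pass through $n$ general points. Then there are general curves $C,Y$ of these types, glued at $n$ points, such that $H^1(\OO_{C\cup Y}(1))=0$ and $Z$ imposes $\min(z,\dim W)$ conditions on $W$. If $g'\le 0$, any $n$ points of $C\cap H$ may serve as gluing points.
\end{lemma}

\begin{proof}
If $g'\le0$, then $C\cap H$ is a general set of points and $H^1(\OO_C)=0$, which gives the claim. If $g'>0$, take a chain of $d'-g'$ lines through $\Gamma$ with $g'$ secant lines attached. This is a scaffold with $H^1(\OO(1)(-\Gamma))=0$. Now apply Lemmas \ref{irred} and \ref{free1}.
\end{proof}

\begin{proposition}\label{quadrics}
For $r\ge3$, the following have maximal rank in degree $2$: all BN types, all types $(d,0)$, and all types $(d,-1)$ with $\chi_2\le N$.
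\end{proposition}

\begin{proof}
We use induction on $r$. The claim is clear for lines and BN curves in the plane, and for rational curves of degree at most $r$.

If $s\ge1$, then \eqref{R1} gives $s\le r$. Apply Proposition \ref{glue} with $s''=s-1$, $\rho''=0$, $n=r+1$ and $\tau=0$. Here $\delta=1$, so the triple is free. Also $\chi'=r+1=N'$ and $h_1(C)=0$.

If $s\le0$, $g\ge0$ and $d>r$, use Lemma \ref{nsglue} with $C$ a rational normal curve and $n=\min(r,g+1)$. Again $\chi'=N'$.

Let $g=-1$. If $d\le r$, put the main component in $H$ and let $C$ be the line. If $d>r\ge4$, let $C$ be a rational normal curve. Let $Y$ consist of the line and, if $d>r+1$, a rational curve of degree $d-r-1$ glued to $C$ once. In both cases \eqref{bal} holds. There remains a twisted cubic and a line in $\PP^3$. The lines on the quadrics through a twisted cubic form a family of dimension three, so $h_2=0$ for a general line.
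\end{proof}

For the rest of this section $r=3$. Fix a smooth quadric $Q$. For a general line or twisted cubic $C$, the set $C\cap Q$ is general in $Q$.

For a general BN curve $C$ of degree $d'$ not listed in Theorem \ref{twist}, \emph{any $2d'-1$ points of $C\cap Q$ are general}. Indeed, the differential of $C\mapsto C\cap Q$ has kernel $H^0(\NN_C(-2))$, so the image has codimension at most one in $Q^{2d'}$. Hence some $2d'-1$ of the points are general, and the monodromy on the points is transitive.

We glue $C$ to a curve $Y\subset Q$ of bidegree $(a,e-a)$, with $a\le2$, along $n$ points $\Gamma\subset C\cap Q$. We will always use between $1$ and $2\deg -2$ points of the main component of $C$, unless it is a twisted cubic. (For a BN curve, the main component is $C$ itself.) Then $\Gamma$ together with any one further point of $C\cap Q$ is general, so a general $Y$ through $\Gamma$ misses $Z=(C\cap Q)\setminus \Gamma$. The set $Z$ is also general, so it imposes the maximal number of conditions on $\OO_Q(m-a,m-e+a)$.

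Put $k=m-2$ and $G=g-g'$. In this section we use
\[ N'=\binom{k+3}3,\quad N''=(m+1)^2,\quad \chi'=\chi_k(C),\quad \chi''=\chi_m-\chi'=me-G+2d'. \]
Restriction to $Q$ shows that $C\cup Y$ has maximal rank in degree $m$ if $C$ has maximal rank in degree $k$ and \eqref{bal} holds.

Let $(d_m,-j_m)$ be the type with $\chi_m=N$ and $0\le j_m<m$. The next lemma follows the method of \cite{HH1}.

\begin{lemma}\label{lines}
For $m\ge1$, the type $(d_m,-j_m)$ has maximal rank in degree $m$. Moreover, forms of degree $m$ restrict surjectively to any union of at most $(m+2)(m+4)/8$ general lines.
\end{lemma}

\begin{proof}
We have $d_m=(m^2+6m+11)/6-j_m/m$, where
\[ j_m/m=\tfrac56,\,0,\,\tfrac12,\,\tfrac13,\,\tfrac12,\,0\qquad\text{for}\quad m\equiv0,1,2,3,4,5 \pmod 6. \]
The first claim is known for $m=1,2$. For $m\ge3$, take $C$ of type $(d_k,-j_k)$. Then $2m/3+1\le e\le(2m+5)/3$ and $|G|\le m/3+1$.

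If $G\ge0$, take $Y$ of bidegree $(1,e-1)$, glued once to the main component and once to each of $G$ lines. If $G<0$, take for $Y$ a union of $e$ lines of one ruling, of which $e+G$ are glued to the main component. There is room for these points: the main component is a twisted cubic for $k\le2$, and has degree at least $(k^2+k+6)/6$ in general. In both cases $C\cup Y$ smooths to a curve of type $(d_m,-j_m)$, and $\chi'=N'$.

For the second claim, put $L_0=1$, $L_1=2$ and $L_m=L_{m-2}+\lceil m/2\rceil+1$. Then $L_m\ge(m+2)(m+4)/8$. Among $L_m$ lines, place $\lceil m/2\rceil+1$ in a ruling of $Q$. The others meet $Q$ in $2L_{m-2}\le(m+1)\lfloor m/2\rfloor$ general points. These impose independent conditions on $\OO_Q(m,\lfloor m/2\rfloor-1)$, and we conclude by induction.
\end{proof}

\begin{proposition}\label{space}
Every BN type in $\PP^3$ has maximal rank in every degree $m\ge2$.
\end{proposition}

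\begin{proof}
By induction, assume $m\ge3$, \eqref{R1} and \eqref{R2}. We first choose a type $(d',g')$ that satisfies \eqref{bal} and the following conditions, where $e=d-d'$ and $u=\lfloor d'/3\rfloor$.
\begin{enumerate}[(i)]
\item $0\le G\le3e-5$.
\item If $g'<0$, then $(d',g')=(d_k,-j_k)$ and $G\le\min(k-1,2e-2)$.
\item If $g'\ge0$, then $(d',g')$ is a BN type not listed in Theorem \ref{twist}. Either $d'\ge7$, or the type is $(3,0)$ or $(6,3)$, or it is $(5,1)$ and $g\le2$.
\item If $g'\ge0$, then $s\le2u$ and $d\le\max(11,3d'+1)$.
\end{enumerate}

Among the solutions of $kd_0+1-g_0=N'$ with $g_0\le g$ and $3g_0\le4d_0-12$, take the one with $d_0$ largest. For $m=3$ take $(3,0)$ instead, and for $m=4$ omit $(7,5)$. The candidates are then $(4,-1),(5,1),(6,3)$ for $m=4$, and $(6,-1),(7,2),(8,5),(9,8)$ for $m=5$. If $g_0<0$, the next solution is a BN type, so $g-g_0\le k-1$.

\emph{First case: $m\le5$ or $5(d-d_0)\ge3m+2$.} Take $(d',g')=(d_0,g_0)$, so that $\chi'=N'$. For $m=3,4,5$, condition \eqref{R2} reads $g\le2d-10$, $g\le3d-20$ and $g\le4d-35$ respectively. Together with $3g\le4d-12$, this gives (i) and (ii) for each candidate. For $m\ge6$, maximality of $d_0$ gives
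\[ G\le k-1\qquad\text{or}\qquad 3G\le4e+3k-5\le9e-13, \]
and (i) and (ii) follow.

If $g'\ge0$, then $d'\ge(m^2+2m+3)/6$, and (iii) holds. From \eqref{R1} and $\rho\ge0$ we get
\[ s\le\frac{N-6}{3m-4},\qquad d\le\frac{N+3m-10}{m-4/3}. \]
The second inequality gives the bound on $d$ in (iv). For $m=3,\dots,8$, the first gives $s\le m-1$, while $2u\ge2,4,4,6,6,8$ respectively if $s\ge1$. For $m\ge9$, it gives $s\le(m^2+2m-9)/9\le2u$.

\emph{Second case: $m\ge6$ and $5(d-d_0)\le3m+1$.} Take
\[ e=\max(3,d-d_0),\qquad g'=\min(g,\lfloor4d'/3\rfloor-4). \]
Then $G\le\lceil4e/3\rceil\le3e-5$. With this choice of $g'$, the number $\chi'$ increases with $d'$, and $d'\le d_0$. So $\chi'\le N'$. From $d_0\le(N'-5)/(k-4/3)$ we obtain
\[ \chi''\le\frac{m(3m+1)}5+\frac{m^2}3+\frac{10m}9+4\le(m+1)^2 .\]
By \eqref{R2}, $d'\ge d_k\ge m+2>e$, and $d'=8$ can occur only with $g\le1$. This gives (iii) and (iv).

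It remains to construct a BN curve $C\cup Y$.

If $g'<0$, take $Y$ of bidegree $(1,e-1)$ through $G+1\le2e-1$ points. Use one point on each line of $C$ and $g+1\le k-j_k$ points on the main component, which has degree $d_k-j_k$. The union is connected and nonspecial.

If $g'\ge0$ and either $G<e-3$ or $e=2$, take $Y$ of bidegree $(1,e-1)$ with $n=G+1\le e$. By (iv), the number of points is within our limits. As $H^1(T_Y(-\Gamma))=0$, the union is BN.

Otherwise take $Y$ of bidegree $(2,e-2)$, which is nonspecial of genus $e-3$. Then
\[ n=G-e+4=s+d'-g'+1. \]
By (i), $1\le n\le2e-1$. By (iii) and (iv), either $n\le2d'-2$, or $d'=3$ and $n\le6$.

Consider $\CC\to(\PP^3)^n$. The preimage of $Q^n$ has codimension $n$ at $(C,\Gamma)$ and dominates $Q^n$. So the fiber has the expected dimension and the map is flat at that point. Hence $C$ can follow a deformation of $(Y,\Gamma)$ to a general pointed curve of its type in $\PP^3$. By Theorem \ref{interp}, $\Gamma$ then becomes general in $(\PP^3)^n$. By Lemma \ref{irred}, it suffices to find a scaffold through this $\Gamma$ whose union with $Y$ is an unobstructed BN curve.

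Take one twisted cubic, then $d'-3u$ lines, then $u-1$ more twisted cubics. Glue the later pieces to the first cubic so as to reach genus $g'$. This is possible because $g'\le d'+u-4$. If each cubic has five imposed points and each line has two, there is room for $d'+u+1-g'$ points of $\Gamma$. Assign these, starting with the first cubic. If $s>u$, there remain $s-u\le u$ points, and we give one to each of the last $s-u$ cubics.

Attach the pieces to $Y$ in order. The Brill-Noether number drops only when a cubic is attached at six points. These steps come at the end, unless $s=2u$, in which case the first step is also of this kind. In that case $e\ge6$, by $\rho\ge0$ and (iii). So the Brill-Noether number stays nonnegative throughout, and Lemma \ref{attach} applies at every step.
\end{proof}

\section{Curves in higher dimensional spaces.}

Let $S(r,m)$ be the statement that the following types have maximal rank in degree $m$: all BN types, all types $(d,0)$ and, if $r\ge4$, all types with $1-m\le g<0$ and $\chi_m\le N$. We have proved $S(r,2)$ and $S(3,m)$.

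In the next two propositions $r\ge4$ and $m\ge3$, and we assume $S(r-1,m)$ and $S(r,m-1)$. We return to the notation at the end of Section 3. Put
\[ x=\frac{(r+1)(r+2)\cdots(r+m-1)}{m!\,(m-1)},\qquad\text{so that}\quad N'=m(m-1)x,\quad N''=r(m-1)x. \]
For $m\ge4$, the quotient $x/(m(r-2))$ increases with $r$. For $m\ge5$ it does not decrease with $m$. Its values at $(r,m)=(4,4)$ and $(4,5)$ then give
\begin{equation}\label{xbound}
x\ge0.35\,m(r-2)\quad\text{if } m\ge4,\qquad\qquad x\ge0.7\,r\quad\text{if }(r,m)\ne(4,3).
\end{equation}
For $m=3$, the second bound follows directly from $x=(r+1)(r+2)/12$.

\begin{proposition}\label{nonspecial}
The nonspecial types in $S(r,m)$ have maximal rank in degree $m$.
\end{proposition}

\begin{proof}
Assume $d\ge2$. Write $d'=d-e$ and $G=g-g'$, so that $\chi''=me-G+d'$. Put
\[ \gamma(e)=\min\big(g,\max(0,d-e-r)\big)\quad\text{if } g\ge0,\qquad \gamma(e)=\min(0,g+e)\quad\text{if } g<0. \]
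Then $|g-\gamma(e)|\le e$. Take the least $e\ge1$ for which the choice $g'=\gamma(e)$ gives $\chi'\le N'$. If it also gives $\chi''\le N''$, keep this $g'$.

Otherwise $(m+1)e>N''-d'$, while $(m-2)d'\le N'-r-1$. For $m=3$ this gives $e\ge3$. For $m\ge4$, \eqref{xbound} gives $e>0.28(m-1)(r-2)^2$, so $e\ge m$ and $3\kappa>m-1$. In this case, lower $g'$ until $\chi'=N'$. By minimality of $e$, we have $g'\ge\gamma(e-1)-(m-2)$, and $\gamma(e-1)\ge0$. Hence
\[ g'\ge2-m,\qquad G\le e+m-3,\qquad d'\ge mx-1\ge r+m-3. \]

In both cases \eqref{bal} holds and $(d',g')$ is covered by $S(r,m-1)$. We now choose $Y$ and apply Lemma \ref{nsglue}.

Suppose $g\ge0$. Take $g''=\min(g,G,\max(0,e-r+1))$ and $n=G-g''+1$. If $g'$ was not lowered, or if $m=3$, then $n\le\min(e+1,r)$. Otherwise $n\le r+m-3\le\min(d',\nu)$, by \eqref{nu1}. If $g'\ge0$, then either $n=1$ or $n\le G-e+r\le d'-g'$. If $g'<0$, glue each line once and the main component $g-g''+1\ge1$ times. The union is connected and nonspecial.

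Suppose $g<0$. If $G\ge0$, then $G\le m-2<e$. Let $Y$ be rational, glued once to the main component and once to each of $G$ lines. If $G<0$ and $r\ge5$, let $Y$ consist of $-G$ free lines and, if $e+G>0$, a rational curve of degree $e+G$ glued once to the main component. This type is covered by $S(r-1,m)$, because $\chi''\le N''$.

If $G<0$ and $r=4$, let $Y$ consist of $e$ general lines, of which $e+G$ are glued to the main component. If $e+G=0$, then $e\le m-1$. If $e+G>0$, then $d'\ge mx-1$ in both cases above, and $\chi''\le N''$ gives $e\le(3m-4)x/m$. Then $e+G$ is at most the degree $d'+g'$ of the main component. In either situation $e\le(m+2)(m+4)/8$, so $Y$ has maximal rank by Lemma \ref{lines}.

In all cases with $g<0$, the union smooths to a rational curve and $-g$ lines.
\end{proof}

\begin{proposition}\label{special}
Every BN type with $s\ge1$ has maximal rank in degree $m$.
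\end{proposition}

\begin{proof}
We look for data as in Proposition \ref{glue} such that \eqref{bal} holds and the triple $(d',g',n)$ is free. Freeness is automatic if $z=0$. By Lemma \ref{free1}, it also holds if $\delta\le1$. Note that
\[ \chi'=(m-2)d'+1-\delta+n,\qquad \chi''=(m-1)e+r-s''+z. \]
By \eqref{R1} and $d\ge r(s+1)$, we may assume
\begin{equation}\label{sbound} ((m-1)r-1)s\le N-r-3. \end{equation}

If $(r,m)=(4,3)$, then $s\le4$, and we may assume $d\ge s+11$ by \eqref{R2}. Take $d'=8$. Let $(\delta,n,\tau)=(1,7,0)$ if $s=1$, and $(\delta,n,\tau)=(2,8,1)$ if $s\ge2$. Then $\chi'=15=N'$ and all the conditions hold. We exclude $(4,3)$ from now on.

For $m\ge4$, \eqref{sbound} gives $s\le6mx/11$. For $m=3$, it gives $3x-s\ge((4r-9)x+r+3)/(2r-1)$. With \eqref{xbound}, both imply
\begin{equation}\label{star} s+\max(r,m)\le mx. \end{equation}

\emph{Step 1: the candidates.} For each $d'$ with $s+r\le d'\le d-r+1$, take $e=d-d'$ and $s''=\min(s,\lfloor\kappa\rfloor-1)$. Take $\tau=0$ if $\delta\le1$, and $\tau=1$ otherwise.

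If $\delta\ge1$, then $\rho''\le r-2$ and $s''+1-\rho''\ge\kappa-r+1$. So \eqref{dprime} gives
\begin{equation}\label{delta} r\delta\le d'-\kappa+r-1. \end{equation}
The hypothesis on $d'$ in Proposition \ref{glue} follows from $d'\ge s+r$ if $\delta\le1$, and from \eqref{dprime} otherwise. The lower bounds on $n$ hold if $n\ge\max(s''+2,r+2)$. They also hold for $n=\min(d',\nu)$.

Put $\alpha=m-2-1/r$. By \eqref{delta},
\begin{equation}\label{alpha} \chi'\ge\alpha d'+n=\alpha z+(\alpha+1)n. \end{equation}
For $\delta\ge2$, Lemmas \ref{free1} and \ref{free2} together with \eqref{delta} show that the triple is free if
\begin{equation}\label{crit} n+\kappa\ge z+3r-1\qquad\text{or}\qquad n+\kappa\ge\Omega+r-1. \end{equation}
Let $\Phi(d')$ be the value of $\chi'$ for $n=\min(d',\nu)$, and put $\theta=\min(N',\chi_m-N'')$. Condition \eqref{bal} holds whenever $\theta\le\chi'\le N'$.

\emph{Step 2: if $\Phi(d')<\theta$, then $d-d'-1\ge(r-1)x$.} Put $y=(d-d'-1)/(r-1)$ and suppose $y<x$. With $n=\min(d',\nu)$, we have $\chi''\ge N''+1$. Hence
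\[ z\ge(m-1)x-(r+m-2)+(m-1)(r-1)(x-y)>0. \]
So $n=\nu$. By \eqref{nu1} and \eqref{nu2}, $n\ge\lambda y+c$, where
\[ (\lambda,c)=(3,r-2)\quad\text{if } m=3,\qquad (\lambda,c)=\Big(3+\frac5{r-2},\,r-7\Big)\quad\text{if } m\ge4. \]
In both cases $\alpha(m-1)(r-1)\ge(\alpha+1)\lambda$. Therefore \eqref{alpha} gives
\[ \Phi(d')-N'\ge\alpha\big((m-1)x-r-m+2\big)+(\alpha+1)(\lambda x+c)-m(m-1)x. \]
For $m=3$, the right side equals $(5\alpha-3)x+r-2-3\alpha$, which is positive. For $m\ge4$, we have $(2+1/r)(m-1)\le\frac52(\alpha+1)$ and $(\lambda-\frac52)x\ge2.1m$. So the right side is at least
\[ (\alpha+1)(1.1m-5)+r+m-2>0. \]
Both contradict $\Phi(d')<N'$.

\emph{Step 3: the choice.} By Step 2, $\Phi(d-r+1)\ge\theta$. Let $d'$ be the least candidate with $\Phi(d')\ge\theta$. Choose $n\le\min(d',\nu)$ so that $\chi'=\min(\Phi(d'),N')$. Then \eqref{bal} holds. It remains to check the lower bounds on $n$ and freeness.

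Suppose $d'=s+r$. Then $\delta\le1$, so we are done if $n=\min(d',\nu)$. Otherwise $\chi'=N'$, and \eqref{star} gives $1\le z=(m-1)d'+1-\delta-N'\le1-\delta$. Thus $\delta=0$ and $n=s+r-1$, which satisfies the hypotheses of Proposition \ref{glue}.

Suppose $d'>s+r$. Step 2, applied to $d'-1$, gives $\kappa\ge x$. In particular $e>6$ if $r=4$, so \eqref{nu2} holds without correction. If $\Phi(d')>N'$, compare $\chi'=N'$ with $\Phi(d'-1)<N'$. Since $\delta$ does not decrease with $d'$, we get
\[ n\ge\min(d'-1,\bar\nu)-m+3, \]
where $\bar\nu$ is the value of $\nu$ for the candidate $d'-1$. So either $z=0$, in which case we are done, or one of the following two cases holds.

\emph{Case A: $\chi'=N'$ and $1\le z\le m-2$.} Here $(m-1)d'=N'-1+z+\delta$, so $d'\ge mx+\delta/(m-1)$. By \eqref{xbound} and \eqref{star},
\[ n\ge mx-m+2\ge\max(s+2,r+2). \]
If $(r,m)=(5,3)$, then $2d'=21+\delta$, and \eqref{delta} forces $\delta=1$. In the other cases, if $\delta\ge2$, then
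\[ n+\kappa-z\ge(m+1)x+\frac2{m-1}-2m+4\ge3r-1. \]
For $m=3$ and $r\ge6$, the last inequality reads $(r+1)(r+2)\ge9r$. For $(r,m)=(4,4)$ it holds because $x=35/12$. In the remaining cases it follows from \eqref{xbound}. So \eqref{crit} holds.

\emph{Case B: $n\ge\frac{3r}{r-2}\kappa+r-1-m$.} By $\kappa\ge x$ and \eqref{xbound}, we have $n\ge\kappa+r+1$, so the lower bounds on $n$ hold. The second condition in \eqref{crit} holds as soon as
\[ \Big(4+\frac6{r-2}\Big)x\ge\Omega+m. \]
For $(r,m)=(4,8)$ this reads $41.25\ge39$, and for $(5,7)$ it reads $66\ge53$. For $m=7$ and $r\ge6$, we even have $4x\ge\Omega+7$: at $r=6$ this is $88\ge71$, and the left side grows by a larger factor as $r$ increases. Since $x/m$ does not decrease with $m$, only the cases $m\le6$ and $(r,m)=(4,7)$ remain.

In these cases, suppose that the first condition in \eqref{crit} fails, that is, $d'>2n+\kappa-3r+1$. Substitute this and the lower bounds for $n$ and $\kappa$ into $\alpha d'+n\le m(m-1)x$. Using $m-\frac94\le\alpha\le m-2$ and $7/r\le 7/(r-2)$, we obtain
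\[ \Big(-m^2+8m-11+\frac{12m-28}{r-2}\Big)x<(m-3)r+2m^2-2m-1. \]
The following table shows that this is impossible. It uses \eqref{xbound}, the bound $x\ge3(r-2)$ for $m=6$ and $r\ge6$, and the value $x=5$ for $(r,m)=(4,7)$.
\[
\begin{array}{l|c|c}
 & \text{left side is at least} & \text{right side}\\ \hline
m=3,\ r\ge 5 & 14 & 11\\
m=4 & 7r+14 & r+23\\
m=5 & 7r+42 & 2r+39\\
m=6,\ r\le5 & 96 & 3r+59\\
m=6,\ r\ge6 & 3r+126 & 3r+59\\
m=7,\ r=4 & 120 & 99
\end{array}
\]
So \eqref{crit} holds in every case.
\end{proof}

\begin{theorem}\label{main}
Let $r\ge3$, $g\ge0$ and $(r+1)d-rg-r(r+1)\ge0$. Let $C\subset\PP^r$ be a general Brill-Noether curve of degree $d$ and genus $g$ over an algebraically closed field of any characteristic. Then every restriction map $H^0(\OO_{\PP^r}(m))\to H^0(\OO_C(m))$ has maximal rank. In particular, for $m\ge2$,
\[ h^0(\mathcal I_C(m))=\max\Big(0,\ \binom{m+r}r-(md+1-g)\Big). \]
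\end{theorem}

\begin{proof}
For $m\le1$ the map is injective. Propositions \ref{quadrics} and \ref{space} give $S(r,2)$ and $S(3,m)$. Propositions \ref{nonspecial} and \ref{special} then give $S(r,m)$ for all $r\ge3$ and $m\ge2$, by induction on $r+m$. Maximal rank in a given degree is an open condition. By Lemma \ref{mult}, surjectivity in one degree $m\ge2$ persists in all higher degrees. So only finitely many degrees impose a condition on $C$, and the general curve has maximal rank in all of them.
\end{proof}

\end{document}
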